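# Friedan–Qiu–Shenker theorems for simply laced W-algebras and for $\mathcal W_\infty$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the unitary principal W-algebras of types $A,D,E$, and their unitary modules when the central charge is below the rank. We also classify the unitary simple quotients of the universal two-parameter algebra $\mathcal W(c,\lambda)$. Besides four familiar families, there is a discrete series indexed by two integers, which comes from cosets at negative level.

## 1. Introduction

Let $\mathfrak g$ be a simply laced simple Lie algebra of rank $r$ and Coxeter number $h$. For $k\ne-h$, let $\mathcal W^k(\mathfrak g)$ be its principal W-algebra, with simple quotient $\mathcal W_k(\mathfrak g)$ and central charge $c$. Put
$$c_\ell=r\Big(1-\frac{h(h+1)}{(\ell+h)(\ell+h+1)}\Big).$$

### Previous results

Arakawa, Creutzig and Linshaw [ACL] proved that $\mathcal W_k(\mathfrak g)$ is unitary for $c=c_l$ with $l\in\mathbb Z_{\ge0}$, extending [GKO, ALY, AJ]. Kac, Möseneder Frajria and Papi [KMP] recently proved unitarity for all $c\ge r$, extending the $\mathfrak{sl}_3$ case [CTW].

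The converse, that no other values occur, is the Friedan–Qiu–Shenker theorem for $\mathfrak{sl}_2$ [FQS]. For $\mathfrak{sl}_3$ it is due to Mizoguchi (see the introduction of [CTW]). In higher rank it has long been expected, but we know of no proof.

The algebra $\mathcal W(c,\lambda)$ [GG, Li] interpolates the algebras $\mathcal W^k(\mathfrak{sl}_N)$. Its known unitary quotients include the $\mathcal W_k(\mathfrak{sl}_N)$ above and the $SL(2,\mathbb R)/U(1)$ parafermions [DPL]. The unitary quasifinite modules of the linear Lie algebra $W_\infty$ were classified in [KL].

### New results

**Theorem A.**

1. $\mathcal W_k(\mathfrak g)$ is unitary if and only if $c\ge r$ or $c=c_l$ for some $l\in\mathbb Z_{\ge0}$.
2. Let $c<r$. Then $\mathcal W^k(\mathfrak g)$ has a nonzero unitary module only if $c=c_l$ for some $l\in\mathbb Z_{\geq 0}$. In that case its irreducible unitary modules are exactly the irreducible $\mathcal W_k(\mathfrak g)$-modules.

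The "only if" in (1) and the exclusion of all other modules in (2) are new for $r\ge3$. Now put
$$c(n,l)=\frac{l(n-1)(2n+l+1)}{(n+l)(n+l+1)},\qquad \lambda(n,l)=\frac{(n+l)(n+l+1)}{(n-2)(n+2l)(3n+2l+2)}.$$

**Theorem B.** Let $c\neq0$. The simple quotient of $\mathcal W(c,\lambda)$ is unitary exactly in the following cases.

* (i) $(c,\lambda)=(c(n,l),\lambda(n,l))$ with integers $n\ge3$, $l\ge1$.
* (ii) $c\ge N-1$ and $\lambda=\dfrac{N^2-1}{(N-2)(3N^2-N-2+(N+2)c)}$ for an integer $N\ge3$.
* (iii) $(c,\lambda)=(c(n,1),\lambda(n,1))$ with real $n<-2$.
* (iv) $(c,\lambda)=(c(n,l),\lambda(n,l))$ with $n=-2l-m$ and integers $l,m\ge2$.
* (v) $\lambda=0$ and $c\in2\mathbb Z_{>0}$.

For $c=0$ the simple quotient is $\mathbb C$. To our knowledge, both the completeness of the list and the two-parameter series (iv) are new. The central charges in (iv) are
$$c=\frac{l(2l+m+1)(3l+2m-1)}{(l+m)(l+m-1)}.$$

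### Method

Arakawa and Jiang [AJ] identify a W-algebra with a coset by constructing a weight-three generator whose modes determine the invariant form. Their generator lies in the commutant of $\widehat{\mathfrak{gl}}_l$ in $\widehat{\mathfrak{sl}}_{l+1}$ at level $n$, and satisfies
$$W_{(5)}W=\frac{6n^3l(n-1)(n-2)(n+2l)(2n+l+1)(3n+2l+2)}{(n+l)(n+l+1)}\,\mathbf 1. \tag{1}$$
We use cosets and this generator to follow the invariant form away from positive integer parameters. Continuing the generator to $n+2l=-m$ gives the series (iv). Its zero mode, through the affine Yangian, produces negative vectors at the points not on our list.

### Conventions

An antilinear involution of a vertex operator algebra $V$ with $V_0=\mathbb C\mathbf 1$ and $L_1V_1=0$ defines an invariant Hermitian form with $(\mathbf 1,\mathbf 1)=1$. Its radical is the maximal ideal. A simple $V$ is *unitary* if this form is positive definite for some involution. A quasi-primary vector $a$ is *Hermitian* if $a_m^\dagger=a_{-m}$. Modules are ordinary modules.

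## 2. Proof of Theorem A(1)

Sufficiency is in [ACL, KMP]. A unitary algebra has $c\ge0$, so assume $0\le c<r$.

With $t=k+h$ we have $c=r-rh(h+1)(t-1)^2/t$, so $t>0$ and $t\ne1$. Feigin–Frenkel duality $t\leftrightarrow1/t$ holds at all noncritical levels [KMP]. We may therefore write $t=(\ell+h)/(\ell+h+1)$ with real $\ell\ge0$, and then $c=c_\ell$. We must show that $\ell$ is an integer.

### 2.1. The coset functor

Let $\ell+h\notin\mathbb Q_{\le0}$. For a graded level-$\ell$ module $X$ in the Kazhdan–Lusztig category, put
$$C(X)=(X\otimes L_1(\mathfrak g))^{\mathfrak g[t]}.$$
We use two results of [ACL, Main Theorem 2 and §2].

* $C(V^\ell(\mathfrak g))\cong\mathcal W^k(\mathfrak g)$, and these spaces form a vector bundle as $\ell$ varies.
* $C(X)$ is the generalized kernel of the diagonal Sugawara operator $L_0$.

So $C$ is exact, and $\mathcal W^k(\mathfrak g)$ is an orthogonal summand of $V^\ell(\mathfrak g)\otimes L_1(\mathfrak g)$. Its radical is $C(\operatorname{Rad}V^\ell(\mathfrak g))$. For real $\ell$, we call the Hermitian form that comes from the compact real form of $\mathfrak g$ *standard*.

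Let $Q$ be the root lattice, $\theta$ the highest root, and $E_\nu$ the irreducible $\mathfrak g$-module of highest weight $\nu$.

**Lemma 1.** Let $X$ be a quotient of the Weyl module with top $E_\nu$ in weight $j$, where $\nu\in Q$. Then $C(X)$ vanishes in weights below $j+|\nu|^2/2$. For the Weyl module itself, $C(X)$ is one-dimensional in that weight.

*Proof.* The Weyl module tensored with $L_1(\mathfrak g)$ is induced from $E_\nu\otimes L_1(\mathfrak g)$, so it is filtered by Weyl modules of level $\ell+1$. Only the vacuum modules among them contribute to $C$, and each contributes a line. Thus $C$ of the Weyl module has the graded dimension of $(E_\nu\otimes L_1(\mathfrak g))^{\mathfrak g}$. In the lattice algebra $L_1(\mathfrak g)$, the module $E_\nu$ first occurs in weight $|\nu|^2/2$, with multiplicity one. ∎

**Lemma 2.** Let $\ell>0$ and $\ell+h=p/q$ in lowest terms. If $\nu\neq0$ is a dominant weight linked to $0$ at level $\ell$, then $|\nu|^2/2\ge(p-h+1)^2$.

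*Proof.* Linkage [KK] means that $\nu+\rho=w\rho+p\beta$, with $w$ in the Weyl group and $\beta\in Q$. Here $\beta\ne0$.

The Voronoi cell of $Q$ is defined by $|(x,\alpha)|\le1$ for all roots $\alpha$ [CS, Ch. 21]. It therefore contains every $w\rho/(h-1)$, so $|(w\rho,\beta)|\le(h-1)|\beta|^2/2$ for every $w$. Hence $(\nu,\beta)\ge(p-h+1)|\beta|^2$. Now use Cauchy–Schwarz and $|\beta|^2\ge2$. ∎

**Proposition 3.** Let $l\ge1$ be an integer and $d=(l+1)(l+2)$. For $\ell>l-1$, the standard form on $\mathcal W^k(\mathfrak g)$ is positive definite in weights below $d$. For $l-1<\ell<l$, it is nondegenerate in weight $d$, with exactly one negative direction.

*Proof.* First let $\ell>l-1$ and $\ell\ne l$. If $\ell$ is irrational, $V^\ell(\mathfrak g)$ is simple. If $\ell$ is rational, then $p-h+1\ge l+2$. This is clear for $q=1$, and for $q\ge2$ we have $p-h+1\ge2\ell+h+1>2l+1$. Since $(l+2)^2>d$, Lemmas 1 and 2 show that the form is nondegenerate in weights at most $d$.

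Now let $\ell=l$, and let $J^1\supset J^2\supset\cdots$ be the Jantzen filtration of $V^l(\mathfrak g)$ with respect to the level. The lowest space of $J^1$ is the copy of $E_{(l+1)\theta}$ generated by $e_\theta(-1)^{l+1}\mathbf 1$. This vector has squared norm
$$(l+1)!\,\ell(\ell-1)\cdots(\ell-l),$$
which has a simple zero at $\ell=l$. So $J^2$ starts in weight at least $l+2$.

By Lemmas 1 and 2, a composition factor starting in weight at least $l+2$ contributes to $C$ only in weights at least $l+2+(l+1)^2=d+1$. This also applies to the factors of the maximal submodule of the Weyl module with top $E_{(l+1)\theta}$ in weight $l+1$. Consequently $C(J^1)$ starts in weight $d$, where it is a line, and $C(J^2)_d=0$.

The coset is an orthogonal summand that varies analytically with $\ell$, so its Jantzen filtration is $C(J^i)$. Its determinant in weight $d$ therefore has a simple zero at $\ell=l$, and its lower determinants do not vanish there. For large integers $\ell$ the form is positive definite in weights at most $d$. The proposition follows by continuity. ∎

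### 2.2. Other involutions

Let $l-1<\ell<l$ and $V=\mathcal W_k(\mathfrak g)$. Proposition 3 rules out the standard form $(\,,)$. Suppose that another involution gives a positive definite form $\langle\,,\rangle$.

Then $(a,b)=\langle ga,b\rangle$, where the automorphism $g$ is the product of the two involutions. It is self-adjoint for $\langle\,,\rangle$. The sum of its eigenspaces with positive eigenvalues is a subalgebra. This subalgebra contains all weights below $d$, and $(\,,)$ is positive definite on it. Hence

$(*)$ the standard form is positive definite on the subalgebra $V'$ generated by the weights below $d$.

Under the Miura map, the strong generators of $\mathcal W^k(\mathfrak g)$ have the basic Weyl group invariants as their terms of top degree. If $a,b$ have top terms $P_1,P_2$, then the top-degree term of $a_{(1)}b$ is a nonzero constant times $(dP_1,dP_2)$.

We use the theorem of Arnold and Givental [Gi]. Modulo decomposable invariants, this operation is multiplication in the Jacobian algebra of the corresponding simple singularity, followed by an invertible graded operator. Invariants of degree $j$ correspond to elements of degree $j-2$. The Jacobian algebra is generated by the coordinates. So $V$ is generated by its conformal vector and by fields of the following weights:

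| $A_r$ | $D_r$ | $E_6$ | $E_7$ | $E_8$ |
|---|---|---|---|---|
| $3$ | $4,\ r$ | $5,\ 6$ | $6,\ 8$ | $8,\ 12$ |

If $d$ is not in this list, then $V'_d=V_d$, contradicting $(*)$. Two cases remain.

**Type $D_r$ with $d=r$.** Let $\tau$ be a reflection in $O(2r)$ that fixes $e_\theta$. By the proof of Lemma 1, $\tau$ has the same graded trace on the coset as on $L_1(\mathfrak g)^{\mathfrak g}$. There its first odd vector is the product of all $2r$ fermions, of weight $r$. Since $V'_d$ has codimension at most one, it is the $\tau$-even part of $V_d$.

At $\ell=l$, the null vector corresponds to the invariant pairing between the copies of $E_{(l+1)\theta}$ generated by $e_\theta(-1)^{l+1}\mathbf 1$ and by the lattice vector $e^{(l+1)\theta}$. Both vectors are fixed by $\tau$, so the null vector is even. The sign change therefore occurs in $V'_d$, contradicting $(*)$.

**Types $E_6,E_7$ with $d=6$, and $E_8$ with $d=12$.** Here $c<6/7$, $c<7/10$ and $c<21/22$ respectively. Also $V$ has a nonzero Virasoro primary of weight $\Delta=5$, $6$, $8$ respectively.

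By [FQS], $c=1-6/(m(m+1))$ for an integer $m$, we have $\Delta\le(m-1)(m-2)/4$, and $4m(m+1)\Delta+1$ is a square. For $E_6$ and $E_7$ we have $m\le5$, so $\Delta\le3$, a contradiction. For $E_8$ we get $m\in\{8,9,10\}$, but $2305$, $2881$ and $3521$ are not squares.

This proves Theorem A(1). ∎

## 3. Proof of Theorem A(2)

The next proposition generalizes Gomes's argument for the Virasoro algebra at $c=0$ [Go].

**Proposition 4.** Let $M$ be a unitary module over a vertex operator algebra $V$ of central charge $c$. Let $I$ be a proper ideal, stable under the involution, whose lowest weight exceeds $c/16$. Then $I$ annihilates $M$.

*Proof.* Replace $V$ by $V/\operatorname{Ann}M$, and suppose that $I\ne0$. Choose a nonzero Hermitian vector $a$ of lowest weight in $I$. It is primary. For $u\in M$ and $0<z<1$,
$$\langle u,Y(a,1/z)Y(a,z)u\rangle=\Big\|\sum_m z^{-m}a_mu\Big\|^2\ge0. \tag{2}$$
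This is not identically zero, so there is a largest $j\in\mathbb Z$ with $b=a_{(j)}a\ne0$. By maximality $b$ is primary. It lies in $I$, so its weight $\Delta$ exceeds $c/16$.

Multiply (2) by $(1/z-z)^{j+1}$ and let $z\to1$. This shows that the form $q(u,u')=\langle u,Y(b,1)u'\rangle$ is positive semidefinite.

The module $M$ is generated over the Virasoro algebra by its homogeneous primary vectors $w$. If $q(w,w)=0$ for all of them, Cauchy–Schwarz gives $Y(b,z)w=0$, and then $b$ annihilates $M$. So we may choose such a $w$ with $q(w,w)=1$.

Put $T(z)=\sum L_mz^{-m}$, $z=1-\epsilon$ and $\tau=\Delta/\epsilon^2$. Applying $q$ to the partial sums of $(T(z)-\tau)w$ gives
$$\langle w,(T(1/z)-\tau)\,Y(b,1)\,(T(z)-\tau)w\rangle\ge0. \tag{3}$$
As $\epsilon\to0$, the leading term is determined by the coefficients of $b$ in $Y(\omega,x)b$ and in $Y(\omega,x)Y(\omega,y)b$. These are
$$\frac{\Delta}{x^2}\qquad\text{and}\qquad\frac{\Delta^2}{x^2y^2}+\frac{2\Delta}{xy(x-y)^2}+\frac{c}{2(x-y)^4}.$$
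With $x=\epsilon+O(\epsilon^2)$ and $y=-\epsilon$, the left side of (3) equals
$$\epsilon^{-4}\Big(\frac c{32}-\frac\Delta2\Big)+O(\epsilon^{-3}).$$
This is negative for small $\epsilon$, a contradiction. ∎

Suppose that $c<r$ and that $\mathcal W^k(\mathfrak g)$ has a nonzero unitary module. By [KMP, Theorem 1.1], the existence of such a module makes the invariant form on the algebra positive semidefinite. So $c=c_l$ by Theorem A(1).

The maximal ideal has lowest weight at least $(l+1)(l+2)$. This follows from Proposition 3, and is trivial for $l=0$. On the other hand,
$$c_l=\frac{rl(l+2h+1)}{(l+h)(l+h+1)}\le2l.$$
By Proposition 4, the module factors through $\mathcal W_k(\mathfrak g)$.

Conversely, every irreducible $\mathcal W_k(\mathfrak g)$-module is a multiplicity space in a tensor product of integrable modules, by [Ar] and [ACL, Main Theorem 3]. It is therefore unitary. ∎

## 4. The algebra $\mathcal W(c,\lambda)$

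From now on $V=\mathcal W(c,\lambda)$. For $\lambda\ne0$, define the triality parameters $\mu_i$ by
$$P(u)=\prod_{i=1}^3(\mu_i-u)=-u^3+au^2+b,\qquad P(1)=c,\quad P(2)=1/\lambda .$$
The point $(c(n,l),\lambda(n,l))$ has parameters $\big(n,\ \frac n{n+l},\ -\frac n{n+l+1}\big)$. We use the following results of Linshaw [Li]. The surjectivity in (W2) is from [ALY].

* **(W1)** $V$ is freely generated by one field of each weight $2,3,\dots$, with structure constants in $\mathbb Q[c,\lambda]$. It is generated by its Virasoro field $L$ and a primary field $W$ of weight three, and $W\mapsto-W$ is an automorphism. Moreover
$$W_{(5)}W=\tfrac c3\mathbf 1,\qquad W_{(3)}W_{(1)}W=(31-16\lambda(c+2))W.$$
* **(W2)** Let $N\ge3$ and $t=k+N\neq 0$. Then $\mathcal W^k(\mathfrak{sl}_N)$ is a quotient of $V$ at the parameters $(N,\,N(1-t)/t,\,N(t-1))$, provided $P(1)P(2)\ne0$. The quotient map is bijective in weights at most $N$.
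* **(W3)** For $l\in\mathbb Z_{\ge1}$ and generic $n$, the coset $V^n(\mathfrak{sl}_{l+1})^{\mathfrak{gl}_l[t]}$ is a quotient of $\mathcal W(c(n,l),\lambda(n,l))$.

Let $B$ be the normalized symmetric bilinear form on $V$ with $L_m^T=L_{-m}$ and $W_m^T=W_{-m}$. In a PBW basis its entries are polynomials in $c,\lambda$.

Suppose that $c\ne0$ and the simple quotient is unitary. Then $c>0$. The primary vectors of weight three are the multiples of $W$, and a Hermitian multiple of squared norm $c/3$ must be $\pm W$. So $W$ is Hermitian, and $\lambda$ is real by (W1). Thus **the simple quotient is unitary if and only if $c,\lambda$ are real and $B$ is positive semidefinite on the real span of the PBW basis.**

## 5. The listed points are unitary

Cases (i) and (ii) follow from (W2) and [ACL, KMP]. Case (v) is the limit $n\to\infty$ of case (i). The next proposition gives (iii) and (iv). It uses the signature method of [FGZ], with an auxiliary integrable module as in Björnsson–Hwang [BH].

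**Proposition 5.** Let $n=-2l-m$. Assume either that $l=1$ and $m>0$ is real, or that $l,m$ are positive integers. Then $B$ is positive semidefinite at $(c(n,l),\lambda(n,l))$.

*Proof.* Give $U=V^n(\mathfrak{sl}_{l+1})$ the Hermitian form that comes from the compact real form.

**Step 1: reduction to the coset.** The coefficients of the coset conformal vector and of the generator of [AJ, §5] are rational in $n$, with poles only at $n=0,-l,-l-1$. The commutation of the generator with $\mathfrak{gl}_l[t]$ and formula (1) hold in $U$ for all large integers $n$, hence identically. The generator is Hermitian for large integers $n$, because (1) is positive there. So it is Hermitian for all real $n$.

At $n=-2l-m$, the four factors $n^3$, $n+2l$, $2n+l+1$ and $3n+2l+2$ are negative. The products $(n-1)(n-2)$ and $(n+l)(n+l+1)$ are positive. So (1) is positive, and a real multiple of the generator has the normalization of (W1).

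By (W3) and continuity, we obtain a homomorphism $V\to U^{\mathfrak{gl}_l[t]}$ that preserves the Hermitian forms. It suffices to prove that this coset is positive semidefinite.

**Step 2: signatures.** The module $U$ is irreducible for every real $n<-l-1$. Indeed, a singular vector of dominant weight $\nu$ would have conformal weight $(\nu,\nu+2\rho)/(2(n+l+1))\le0$. The $U(l)$-equivariant signature of $U$ can therefore be computed as $n\to-\infty$. In that limit PBW monomials in an orthonormal basis become orthogonal, and a monomial with $j$ factors has sign $(-1)^j$.

Put $\mathfrak a=\mathfrak{sl}_l$. Let $A\subset U$ be the commutant of the Heisenberg algebra of the centre of $\mathfrak{gl}_l$. For $g\in SU(l)$ put
$$D_\pm=\prod_{j\ge1}\det{}_{\mathfrak a}(1\pm q^j\operatorname{Ad}g).$$
Let $X$ be the character of the charge-zero part of the symmetric algebra on the negative modes of $\mathfrak{sl}_{l+1}/\mathfrak{gl}_l$. A monomial of charge zero contains an even number of these modes. Hence
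$$\operatorname{ch}A=X/D_-,\qquad \operatorname{sign}A=X/D_+ .$$
If $l=1$ these agree, so $A$ is positive definite and we are done.

**Step 3: cohomology.** For $l\ge2$, the $\widehat{\mathfrak a}$-module $K=A\otimes L_m(\mathfrak a)$ has level $-2l$. So the relative semi-infinite complex $(K\otimes\Lambda)^{SU(l)}$ is defined. Here $\Lambda$ is the exterior algebra on the ghost modes $b^i_{-j},c^i_{-j}$ with $j\ge1$, and $i$ indexes a Hermitian orthonormal basis of $\mathfrak a$.

Set $(b^i_j)^\dagger=b^i_{-j}$ and $(c^i_j)^\dagger=c^i_{-j}$. The differential $\delta$ is self-adjoint for the resulting nondegenerate form. The form pairs the $b$'s hyperbolically with the $c$'s, so $\Lambda$ has supercharacter $D_-^2$ and signature $D_+D_-$. Thus the Euler characteristic and the signature of the complex are both equal to
$$\int_{SU(l)}X\,D_-\operatorname{ch}L_m(\mathfrak a)\,dg .$$
Since $\ker\delta=(\operatorname{im}\delta)^\perp$, the cohomology has the same signature as the complex.

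The module $A$ is a graded summand of $U$, so it is free over $U(t^{-1}\mathfrak a[t^{-1}])$. Hence $K$ is free too. Being self-dual, $K$ is also cofree over $U(t\mathfrak a[t])$. For such modules the relative semi-infinite cohomology vanishes outside degree zero [FGZ, Vo]. So in each weight the dimension of $H^0$ equals its signature, and $H^0$ is positive definite.

If $v\in U^{\mathfrak{gl}_l[t]}$, then $v\otimes\mathbf 1\otimes\mathbf 1$ is a cocycle of squared norm $(v,v)$. Hence $(v,v)\ge0$. ∎

## 6. Rank and signs of the form

### 6.1. The Yangian action

Assume $\lambda\ne0$ and $b\ne0$. Write $\mu_i=s/\varepsilon_i$ with $\varepsilon_1+\varepsilon_2+\varepsilon_3=0$, and put
$$\sigma=\varepsilon_1\varepsilon_2\varepsilon_3,\qquad\eta=-s/\sigma,\qquad\kappa^2=\frac1{8\eta\lambda}.$$
Let $\mathcal F$ be the Fock space with $[J_m,J_{m'}]=\eta m\delta_{m,-m'}$ and $J_0=0$. Extend $B$ to $M=V\otimes\mathcal F$ by $J_m^T=J_{-m}$. The dimension of $M_d$ is the number of plane partitions of size $d$.

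With $D$ the total weight operator, define the symmetric operator
$$H=\kappa W_0+\frac1\eta\sum_mJ_{-m}L_m+\frac1{6\eta^2}\sum_{i+j+k=0}{:}J_iJ_jJ_k{:}-\frac s{2\eta}\sum_{m>0}mJ_{-m}J_m+\frac s2D .$$
Put
$$e_j=(\operatorname{ad}H)^jJ_{-1},\qquad f_j=-e_j^T,\qquad \psi_j=[e_j,f_0],$$
$$\psi(u)=1+\sigma\sum_{j\ge0}\psi_ju^{-j-1},\qquad\varphi(u)=\prod_{i=1}^3\frac{u+\varepsilon_i}{u-\varepsilon_i}.$$
The operators $e_1$ and $-f_1$ are the total Virasoro modes of index $-1$ and $1$. Write $e[z^j]=e_j$, extended linearly to polynomials. Then
$$[e_i,f_j]=\psi_{i+j},\qquad\psi(u)\,e[F]=e[F(z)\varphi(u-z)]\,\psi(u),\qquad\psi(u)\mathbf 1=\frac{u-s}u\mathbf 1, \tag{4}$$
with expansions in $u^{-1}$.

On $\mathcal W^k(\mathfrak{sl}_N)\otimes\mathcal F$, with $\mu_1=N$ and $k$ generic, this is the affine Yangian action of Schiffmann–Vasserot and Maulik–Okounkov [SV, MO], in the presentation of [Ts, Pr]. The operator $H$ is their cubic operator with the diagonal boson separated. As a check on the normalization, $H$ has eigenvalues $\varepsilon_i$ on $M_2$, and $\operatorname{tr}_{M_3}H^2=10\sum\varepsilon_i^2$.

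On a fixed weight space of $M$, each relation in (4) is an identity between regular functions of the parameters. By (W2) it holds when $\mu_1$ is a large integer, for either sign of $\kappa$. By Zariski density it always holds.

A *box* is a triple $\square=(i,j,k)\in\mathbb Z_{\ge0}^3$. Boxes are ordered coordinatewise, and plane partitions are the finite order ideals. Define the *content* and the *volume* of a box by
$$x(\square)=i\varepsilon_1+j\varepsilon_2+k\varepsilon_3,\qquad\operatorname{vol}\square=(i+1)(j+1)(k+1).$$

### 6.2. A factorization of the form

**Lemma 6.** For fixed $\varepsilon_i$ and $d$, the form on $M_d$ is nondegenerate for all but finitely many $s$.

*Proof.* Relabel and rescale so that $\varepsilon_1=1$ and $\varepsilon_2\notin\mathbb Q_{\le0}$. Take $s=N$ a large integer and $\ell=\varepsilon_2-N$. By (W2) and §2.1, $V$ agrees in weights at most $d$ with an orthogonal summand of $V^\ell(\mathfrak{sl}_N)\otimes L_1(\mathfrak{sl}_N)$.

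A proper singular vector of $V^\ell(\mathfrak{sl}_N)$ has conformal weight $(\nu,\nu+2\rho)/(2\varepsilon_2)$, with $0\ne\nu\in Q$ dominant. This has absolute value at least $N/|\varepsilon_2|>d$. So the determinant, a rational function of $s$, is nonzero at $s=N$. ∎

The plane partition basis below is the MacMahon module of [FJMM, Pr]. The factorization is modelled on the pairings of shuffle algebras.

**Proposition 7.** The symmetric polynomials in $z_1,\dots,z_d$ act on $M_d$. Their joint spectrum, with multiplicities, consists of the content multisets of the plane partitions of size $d$. They are self-adjoint for a nondegenerate symmetric form $B_*$, and
$$B(v,v')=B_*(\Pi v,v'),\qquad\Pi=\prod_{i=1}^d(z_i-s).$$
All these objects depend regularly on the parameters.

*Proof.* Define $|F\rangle\in M_d$, linearly in $F\in\mathbb C[z_1,\dots,z_d]$, by
$$|z_1^{j_1}\cdots z_d^{j_d}\rangle=e_{j_d}\cdots e_{j_1}\mathbf 1 .$$
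The span of these vectors, over all $d$, is stable under $H$, the $e_j$ and the $f_j$. It is therefore stable under all $J_m$. Using $[H,J_m]$, it is stable under all $L_m$, then under $W_0$, and so under all $W_m$. By (W1), the map $F\mapsto|F\rangle$ is onto $M_d$.

By (4), $\psi(u)$ acts as multiplication of $F$ by $\frac{u-s}u\prod_i\varphi(u-z_i)$. Since $\log\varphi(u)=2\sigma u^{-3}+\cdots$, its coefficients generate all symmetric polynomials. These therefore act on $M_d$. They are self-adjoint for $B$, because $\psi_j^T=\psi_j$.

**Factorization.** By (4), $f_j|F\rangle=|D_jF\rangle$, where
$$D_jF=-\frac1\sigma\sum_{i}[u^{-1}]\Big(u^j\,F|_{z_i=u}\ \frac{u-s}u\prod_{k<i}\varphi(u-z_k)\Big).$$
Here $[u^{-1}]$ extracts a coefficient, and the remaining variables are renumbered in order. Iterating this formula computes $B_s(F,G)=B(|F\rangle,|G\rangle)$.

Define $B_*(F,G)$ by the same iteration, with $(u-s)/u$ replaced by $1/u$. It does not depend on $s$. Each variable is removed exactly once, so $B_s(F,G)=B_*(\Pi F,G)$.

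It follows that $B_*=\lim_{s\to\infty}(-s)^{-d}B_s$. So $B_*$ is symmetric, has rank at most $\dim M_d$, and makes symmetric polynomials self-adjoint. The factorization then gives $\operatorname{Rad}B_*\subset\operatorname{Rad}B_s$. By Lemma 6, $\operatorname{Rad}B_*$ is the kernel of $F\mapsto|F\rangle$ for generic $s$. By continuity and surjectivity it is the kernel for every allowed $s$. Hence $B_*$ descends to a nondegenerate form on $M_d$.

**Spectrum.** By continuity it suffices to treat generic parameters. Then the function
$$\psi_\pi(u)=\frac{u-s}u\prod_{\square\in\pi}\varphi(u-x(\square))$$
has simple poles exactly at the contents of the addable and removable boxes of $\pi$, and these contents are distinct [FJMM, Pr].

We construct by induction an eigenbasis $v_\pi$ with eigenvalues $\psi_\pi$, on which the $e_j$ add a box and the $f_j$ remove one. Such a basis is orthogonal, so $B(v_\pi,v_\pi)\ne0$. For $v=v_\pi$ we have
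$$B(v,\psi_jv)=B(e_0v,e_jv)-B(f_jv,f_0v). \tag{5}$$
In generating series, the last term has poles only at removable contents. So each addable content $x$ is an eigenvalue of multiplication by $z$ on the space of vectors $e[F]v$. By (4), a corresponding eigenvector has $\psi$-eigenvalue $\psi_\pi(u)\varphi(u-x)$.

Different plane partitions have different content multisets, so by counting we obtain a basis in the next weight. Every eigenvalue occurring in $e[F]v$ has the form $\psi_\pi(u)\varphi(u-x)$. Hence the $e_j$ only add boxes, and by transposition the $f_j$ only remove them. ∎

Let $v'$ be the component of $e_0v_\pi$ along $v_{\pi+\square}$, at generic parameters. Equation (5) gives
$$B(v',v')=\sigma^{-1}\operatorname{Res}_{u=x(\square)}\psi_\pi(u)\cdot B(v_\pi,v_\pi). \tag{6}$$

**Corollary 8.**

(a) $V$ is nondegenerate in weights at most $d$ if and only if no box of volume at most $d$ has content $s$.

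(b) Let $\Gamma$ be a connected set of parameters with $c,\lambda$ real, and fix a box $\beta$. Suppose that, on $\Gamma$, we have $x(\beta)=s$ and every box of content $s$ and volume at most $d$ is $\ge\beta$. Then the signature of $V$ in weights at most $d$ is constant on $\Gamma$.

*Proof.* Part (a) is immediate from Proposition 7.

For (b), let $p$ be the number of plane partitions of size $d$ that do not contain $\beta$. On $\Gamma$, the operator $\Pi$ has $p$ nonzero eigenvalues, so its rank is at least $p$. At a generic point of the hyperplane $s=x(\beta)$ the joint spectrum is simple, so $\Pi$ is diagonalizable and has rank at most $p$. This bound persists under specialization.

So $B$ has constant rank on $M_d=\bigoplus_j V_j\otimes\mathcal F_{d-j}$. By semicontinuity it has constant rank, and hence constant signature, on each $V_j$ with $j\le d$. ∎

### 6.3. Signs

**Lemma 9.** Let $\varepsilon_i,s,\kappa$ be real. Label the $\varepsilon_i$ as $\varepsilon',\varepsilon'',\varepsilon$ with $\varepsilon'\varepsilon''<0$. Let $R$ be a plane partition that lies in the coordinate plane of $\varepsilon',\varepsilon''$ and has no box of content $\varepsilon$.

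(a) Near this point there is a real analytic family of eigenvectors $v_R\in M_{|R|}$ such that $B(v_R,v_R)$ is a positive analytic function times
$$\prod_{\square\in R}\frac{x(\square)-s}{x(\square)-\varepsilon}. \tag{7}$$

(b) Suppose that $R$ is a rectangle and that, at this point, its outer corner is its only box of content $s$. Then there is a real vector $w\in V_{|R|}$, with fixed PBW coordinates, such that $B(w,w)$ and $B(v_R,v_R)$ vanish at the point and have the same differential there.

*Proof.* For a partition $\pi$ in this plane, put
$$G_\pi(u)=\frac1u\prod_{\square\in\pi}g(u-x(\square)),\qquad g(u)=\frac{u(u+\varepsilon)}{(u-\varepsilon')(u-\varepsilon'')}.$$
This is Kerov's function [Ke]. Its poles are the addable contents, and its zeros are the removable contents minus $\varepsilon$. Because $\varepsilon'\varepsilon''<0$, they are simple, they interlace, and they determine $\pi$. So all residues of $G_\pi$ are positive, and $G_\pi'<0$ at each zero.

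(a) A plane partition with the same contents as $R$ has no box of content $\varepsilon$, so it lies in the same plane. It has the same function $G$, so it equals $R$. The joint generalized eigenspace of $R$ is therefore a line, spanned by an analytic family $v_R$ with $B_*(v_R,v_R)\ne0$.

By Proposition 7, it remains to check the sign at nearby generic parameters. Since $g(u)/g(u-\varepsilon)=\varphi(u)$, we have
$$\psi_\pi(u)=\frac{u-s}{u-\varepsilon}\cdot\frac{G_\pi(u)}{G_\pi(u-\varepsilon)}.$$
Let $\square$ be addable within the plane, with content $x$. Then
$$0>G'_{\pi+\square}(x-\varepsilon)=-\frac{\varepsilon}{\varepsilon'\varepsilon''}\,G_\pi(x-\varepsilon),$$
so $\sigma G_\pi(x-\varepsilon)>0$. The factor in (6) thus has the sign of $(x-s)/(x-\varepsilon)$. Building $R$ one box at a time gives (7).

(b) Let $R'$ be $R$ without its corner. By continuity from generic parameters, each $f_jv_R$ is a multiple of $v_{R'}$. At the given point $v_R$ lies in the radical of $B$, and $v_{R'}$ does not. So $f_jv_R=0$ there.

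The operators $f_0,f_1$ generate all $J_m$ with $m>0$. Hence $v_R=w\otimes\mathbf 1$ at that point. Since this vector lies in the radical, the variation of $v_R$ does not contribute to the differential of $B(v_R,v_R)$. ∎

### 6.4. The two excluded curves

**Lemma 10.** The form on $V$ is nondegenerate in each of the following cases:

* (a) $(\mu_i)=(\mu,0,0)$ with $\mu>1$ not an integer;
* (b) $\lambda=0$ and $c=2l$ with $l>0$ not an integer.

*Proof.* Fix $d$, and consider the determinant of $V_d$, a polynomial in $c,\lambda$. We first show that near the given point it has no zeros off the curve $b=0$, respectively $\lambda=0$.

In case (a), at nearby points $1/\mu_2$ and $1/\mu_3$ are large and have bounded sum. For a box of volume at most $d$, the equation $i/\mu_1+j/\mu_2+k/\mu_3=1$ then forces $j=k$ and $\mu_1=i-j$.

In case (b), $(1/n,l)$ are local coordinates, with $(\varepsilon_i)=(1,n+l,-n-l-1)$ and $s=n$. For large $|n|$, the equation $x(i,j,k)=n$ forces $j-k=1$ and $l=k-i$.

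Neither can happen near our point, so Corollary 8(a) applies. A polynomial in two variables has no isolated complex zeros. It therefore suffices to show that the determinant is not identically zero on the irreducible curve in question.

For (a), take $\mu=N\ge\max(d,3)$, so that $t=1$ in (W2). The Miura map realizes $\mathcal W^k(\mathfrak{sl}_N)$ as a unitary subalgebra of a Heisenberg algebra, so its form is nondegenerate.

For (b), take an integer $l\ge d$, rescale the currents by $n^{-1/2}$, and let $n\to\infty$ in (W3), as in [Li]. This gives a homomorphism from $\mathcal W(2l,0)$ to the unitary algebra $\mathcal O$ of $GL_l$-invariants in $l$ dual pairs $X_i,Y_i$ of Heisenberg fields.

By Weyl's fundamental theorems, $\mathcal O$ is strongly generated by the fields $\omega_{p,q}=\sum_i{:}\partial^pX_i\,\partial^qY_i{:}$, with no relations in weights at most $d$. So $\dim\mathcal O_d=\dim V_d$. The image of $W$ is proportional to $\omega_{1,0}-\omega_{0,1}$, and $W_{(1)}\omega_{p,q}$ is a nonzero multiple of
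$$(2p+3)\omega_{p+1,q}-(2q+3)\omega_{p,q+1}\equiv(2p+2q+6)\,\omega_{p+1,q}\pmod{\partial\omega_{p,q}}.$$
So the homomorphism is surjective. It is then bijective in weight $d$, and $V_d$ is nondegenerate. ∎

## 7. No other points are unitary

Let $c>0$ and let $\lambda\ne0$ be real. We have $P(1)>0$, and $P$ has no linear term, so $P$ has exactly one real root $\mu>1$. One computes
$$\lambda=\frac{\mu^2-1}{(\mu-2)(3\mu^2-\mu-2+(\mu+2)c)},\qquad c=(\mu-1)\Big(1+\frac{(\mu+1)b}{\mu^2}\Big).$$
So $(\mu,c)$, with $\mu>1$, $\mu\ne2$ and $c>0$, are coordinates on this region. The sign of $\lambda$ is that of $\mu-2$.

### 7.1. The region $\mu>2$, $c<\mu-1$

Write $n=\mu$ and $c=c(n,l)$ with real $l>0$. Take $(\varepsilon_i)=(1,n+l,-n-l-1)$ and $s=n$. Then $\eta>0$ and $\kappa$ is real. Since $\mathcal F$ is positive definite, a negative vector in $M_d$ gives a negative vector in $V$ of weight at most $d$.

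Suppose that $l\notin\mathbb Z$, and put $l_0=\lceil l\rceil$. Let $R$ be the rectangle with corner $(0,l_0+1,l_0)$. Its contents are $x=(j-k)(n+l)-k$.

* If $j\le k$, then $x\le0$.
* At the corner, $1<n-1<x<n$.
* At every other box, $x>n$.

So Lemma 9 applies with $\varepsilon=1$, and exactly one factor in (7) is negative. This gives a negative vector of weight at most $(l_0+1)(l_0+2)$.

Suppose next that $l\ge1$ is real and $n\notin\mathbb Z$, and put $N=\lceil n\rceil$. Take the row ending at $(N,0,0)$, with $\varepsilon=n+l>N$. Then (7) is
$$\prod_{i=0}^N\frac{i-n}{i-n-l}<0.$$
This gives a negative vector of weight at most $N+1$. Only case (i) remains.

### 7.2. The region $\mu>2$, $c\ge\mu-1$

Suppose that $\mu\notin\mathbb Z$. Put $\mu_1=\mu$ and $N=\lceil\mu\rceil$. For $c>\mu-1$, the numbers $1/\mu_2$ and $1/\mu_3$ have negative sum and positive product, so they have negative real parts. A box of content $s$ must then have $i\ge N$. If its volume is at most $N+1$, it is $(N,0,0)$, whose content is not $s$.

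By Corollary 8(a) and Lemma 10(a), the form is nondegenerate in weights at most $N+1$ for all $c\ge\mu-1$. By §7.1 it is indefinite in those weights for $c$ slightly below $\mu-1$. So it is indefinite for all $c\ge\mu-1$. Only case (ii) remains.

### 7.3. The line $\lambda=0$

Let $c=2l$ with $l\notin\mathbb Z$. The form is nondegenerate by Lemma 10(b). The point is a limit, as $n\to\infty$, of points of §7.1 that have a negative vector of weight at most $(l_0+1)(l_0+2)$. So the form is indefinite. Only case (v) remains.

### 7.4. The region $1<\mu<2$

For real $l,m>0$ with $l+m>1$, take
$$(\varepsilon_i)=(l+m,\,-1,\,1-l-m),\qquad s=2l+m. \tag{8}$$
This is the point $(c(n,l),\lambda(n,l))$ with $n=-2l-m$, and $\mu=(2l+m)/(l+m)$. Here $\eta<0$ and $\lambda<0$, so $\kappa$ is again real. With $y=1/(2l+m)$ we have
$$l=\frac{1-1/\mu}y,\qquad m=\frac{2/\mu-1}y,\qquad c=(\mu-1)\Big(1+\frac{1+1/\mu}{y(1/\mu-y)}\Big).$$
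For fixed $\mu$, the function $c$ decreases from $+\infty$ on $0<y\le1/(2\mu)$. At $y=\min(1-1/\mu,\,2/\mu-1)$ it equals
$$c_*(\mu)=\frac{4\mu-2}{2-\mu}.$$
The curve $c=c_*(\mu)$ is case (iii). The region $c>c_*(\mu)$ is parametrized by $l,m>1$.

**Local signs.** Fix integers $l_0\ge1$ and $m_0\ge2$, and put
$$\alpha=(l_0+1,0,l_0),\qquad\beta=(2,m_0,0).$$
We apply Lemma 9 at the point $(l,m)=(l_0,m_0)$.

The rectangle with corner $\alpha$ has $\varepsilon=-1$ and contents $(i-k)(l+m)+k$.

* For $i<k$ the content is at most $-m_0<-1$, so the factor in (7) is positive.
* For $i\ge k+2$ the factor is positive.
* For the $l_0+1$ boxes with $i=k$, and the $l_0$ boxes with $i=k+1$ other than the corner, the factor is negative.
* The corner contributes a positive multiple of $l_0-l$.

Lemma 9(b) therefore gives a vector $w_\alpha\in V_{\operatorname{vol}\alpha}$ such that $B(w_\alpha,w_\alpha)$ vanishes at $(l_0,m_0)$, with differential a positive multiple of $dl$.

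Now let $l_0\ge2$. The rectangle with corner $\beta$ has contents $i(l+m)-j$, all larger than $\varepsilon=1-l-m$. The $2(m_0+1)$ factors with $i\le1$ are negative. Those with $i=2$ are positive multiples of $m-j$. So there is a vector $w_\beta\in V_{\operatorname{vol}\beta}$ such that $B(w_\beta,w_\beta)$ vanishes at $(l_0,m_0)$, with differential a positive multiple of $dm$.

**The part $c<c_*(\mu)$.** The values $0<c<1/2$ are excluded by [FQS]. Consider the connected region $1/2\le c<c_*(\mu)$. Up to permutation, a nonzero box of volume at most $6$ is one of the following, and none has content $s$ in this region.

* $(i,0,0)$. This would make a positive integer a root of $P$.
* $(1,1,0)$. This would give $P(-1)=c+2=0$.
* $(2,1,0)$. This would give parameters $(n,\frac n{n+1},-\frac n{n+2})$, with $c=2(n-1)/(n+2)\ge1/2$. Then either $n\ge2$, contrary to $\mu<2$, or $n<-2$, which means $c=c_*(\mu)$.

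By Corollary 8(a) and Lemma 10(a), the signature of $V_6$ is constant on the region. Take $(l_0,m_0)=(1,2)$ and decrease $l$ slightly. We enter the region, and $w_\alpha\in V_6$ becomes negative. So the region contains no unitary point.

**The part $c>c_*(\mu)$.** Let $l,m>1$, and put $l_0=\lceil l\rceil$ and $m_0=\lceil m\rceil$. By (8), a box $(i,j,k)$ has content $s$ exactly when
$$j-k=(q-2)l+(q-1)m,\qquad q=i-k .$$
There are four possibilities.

* If $q=1$, then $l=l_0$ and the box is $\ge\alpha$.
* If $q=2$, then $m=m_0$ and the box is $\ge\beta$.
* If $q\ge3$, then $i\ge3$ and $j\ge l+2m>m_0$, so the box is $>\beta$.
* If $q\le0$, then $k\ge i\ge2l+m-q(l+m-1)>l_0+1$, so the box is $>\alpha$.

Suppose that $(l,m)\ne(l_0,m_0)$. Then $(l,m)$ lies in one of three connected sets, each having $(l_0,m_0)$ in its closure.

1. *The open square $(l_0-1,l_0)\times(m_0-1,m_0)$.* By Corollary 8(a), the signature is constant in weight $\min(\operatorname{vol}\alpha,\operatorname{vol}\beta)$. Both $w_\alpha$ and $w_\beta$ are negative at $(l_0-\epsilon,m_0-\epsilon)$ for small $\epsilon>0$.
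2. *The edge $\{l_0\}\times(m_0-1,m_0)$.* By Corollary 8(b) for the box $\alpha$, the signature is constant in weight $\operatorname{vol}\beta$. The vector $w_\beta$ is negative at $(l_0,m_0-\epsilon)$.
3. *The edge $(l_0-1,l_0)\times\{m_0\}$.* By Corollary 8(b) for the box $\beta$, the signature is constant in weight $\operatorname{vol}\alpha$. The vector $w_\alpha$ is negative at $(l_0-\epsilon,m_0)$.

In each case the form is indefinite at $(l,m)$. So unitarity forces $l$ and $m$ to be integers, which is case (iv). This completes the proof of Theorem B. ∎
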